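# STABILITY, MORSE INDEX AND YANG–MILLS CONNECTIONS ON K3 SURFACES

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper concerns the second variation of the Yang–Mills functional on a K3 surface with a Ricci-flat Kähler metric. We consider SU(2)- and SO(3)-bundles whose instanton moduli space has virtual dimension $d\ge0$. We prove that a Yang–Mills connection which is not anti-self-dual has Morse index at least $1+d/4$. In particular, every weakly stable Yang–Mills connection is an instanton. We then show that this fails for $d=-4$, the next possible value. The same bound is obtained for irreducible SU(3)-connections, on flat tori, on $S^1\times S^3$, and, after dimensional reduction, for Hitchin's equations on a Riemann surface.

## Introduction

On a closed oriented Riemannian four-manifold, instantons are absolute minima of the Yang–Mills functional. There are other critical points, even on the round sphere [14]. A basic problem is to decide when a *weakly stable* critical point, meaning one with non-negative second variation, must be an instanton.

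Bourguignon, Lawson and Simons [2, 3] proved that this is so on $S^4$ for the groups SU(2) and SU(3). They also showed that a weakly stable SU(2)-connection on a compact homogeneous four-manifold is an instanton or is abelian. Stern [15] treated minimizers on homogeneous four-manifolds for all compact groups; see also [6] for $S^4$. Taubes [16] found a quantitative statement on $S^4$: an SU(2) Yang–Mills connection which is not an instanton has Morse index at least $2|c_2|+2$.

These results depend on the symmetries or the conformal flatness of the base. A K3 surface has no non-zero Killing field and is not conformally flat. The criteria for anti-self-duality that we know on Kähler surfaces, such as that of [9], assume that $F_A^+$ is small. Our main result needs no such assumption.

**Theorem A.** *Let $X$ be a K3 surface with a Ricci-flat Kähler metric and the complex orientation. Let $P$ be a principal SU(2)- or SO(3)-bundle with*
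$$d=-2p_1(\operatorname{ad}P)-12\ \ge\ 0 .$$
*Every Yang–Mills connection on $P$ which is not anti-self-dual has Morse index at least $1+d/4$. In particular, every weakly stable Yang–Mills connection on $P$ is anti-self-dual.*

For SU(2) the hypothesis reads $c_2\ge2$ and the bound is $2c_2-2$. For irreducible SU(3)-connections we obtain the bound $3c_2-7$. The number $d$ is a multiple of $4$, and $d\geq 0$ for every bundle that carries an irreducible anti-self-dual connection. We show by an example that the conclusion about stability can fail when $d=-4$.

The proof also gives a bound of Taubes' type on two homogeneous manifolds.

**Theorem B.** *Let $X$ be a flat four-torus, or $S^1\times S^3$ with the product of round metrics. On an SU(2)-bundle with $c_2\neq0$, every Yang–Mills connection which is not an instanton has Morse index at least $2|c_2|+1$.*

The anti-self-duality equations reduce in dimension two to Hitchin's equations [7]. The corresponding energy is the norm square of the full hyperkähler moment map, in which the Higgs field is not assumed to be holomorphic (see [8] for earlier work on the stability of Yang–Mills–Higgs pairs).

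**Theorem C.** *Let $\Sigma$ be a closed oriented surface of genus $g\ge2$ with a real analytic metric, and let the structure group be SU(2) or SO(3). Every critical point of this energy which does not solve Hitchin's equations has Morse index at least $3g-2$.*

All three theorems are cases of Theorem 4.1. That theorem also covers every compact semisimple group, under a non-degeneracy condition on the curvature.

Three ideas in the proof come from earlier work.

- Averaging the Hessian over a quaternionic structure on the kernel of a Dirac-type operator is due to Taubes [16].
- At a critical point, the failure of the first order equations lies in the cokernel of their linearization. Nagy and Oliveira [13] used this, together with the index theorem, to bound the Morse index in the abelian vortex model, extending work of Cheng [4]. For related arguments on minimal surfaces see [11].
- The principle that fields with commuting components force a reduction of the connection goes back to [2].

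In Section 1 we write the equations in dimensions four and two in a common form. In Section 2 we bound the Morse index by means of the deformations that do not commute with the self-dual curvature. The commuting deformations are studied in Section 3. The main theorem is proved in Section 4, and the example is given in Section 5.

## 1. Quaternionic gauge equations

Throughout, $G$ is a compact connected semisimple Lie group with an invariant inner product on its Lie algebra $\mathfrak g$. We denote by $P$ a principal $G$-bundle and put $V=\operatorname{ad}P$. All fields are smooth.

### 1.1. Anti-self-duality

Let $X$ be a K3 surface with a Ricci-flat Kähler metric, a flat four-torus, or $S^1\times S^3$. Up to scale, the last is $(\mathbb R^4\setminus0)/\mathbb Z$ with the metric $|x|^{-2}g_{\rm eucl}$.

In each case there are global self-dual forms which, in a suitable oriented orthonormal coframe at each point, are
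$$\omega_1=e^{01}+e^{23},\qquad \omega_2=e^{02}+e^{31},\qquad \omega_3=e^{03}+e^{12}.$$
They satisfy $d\omega_i=\theta\wedge\omega_i$ for a single one-form $\theta$. In the first two cases the $\omega_i$ are parallel and $\theta=0$. In the third they are $|x|^{-2}$ times the constant forms, and $\theta=-2\,d\log|x|$. All these data are real analytic.

Define $I_i\alpha=*(\omega_i\wedge\alpha)$ on one-forms. If $e^0,\dots,e^3$ are identified with $1,i,j,k$, then $I_1,I_2,I_3$ are the left multiplications by $i,j,k$. Moreover
$$\langle\alpha\wedge\beta,\omega_i\rangle=\langle I_i\alpha,\beta\rangle .\tag{1.1}$$

For a connection $A$ on $P$ put
$$\mu_i=\langle F_A,\omega_i\rangle\in\Gamma(V),\qquad i=1,2,3 .$$
Then $\sum\|\mu_i\|^2=2\|F_A^+\|^2$, which differs from $\|F_A\|^2$ by a topological constant.

### 1.2. Dimensional reduction

Let $\Sigma$ be as in Theorem C. For a connection $A$ and a form $\phi\in\Omega^1(\Sigma,V)$ put
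$$\mu_1=*\big(F_A-\tfrac12[\phi\wedge\phi]\big),\qquad \mu_2=*d_A\phi,\qquad \mu_3=-d_A^*\phi .$$
Hitchin's equations are $\mu_1=\mu_2=\mu_3=0$. The bundle $T^*\Sigma\oplus T^*\Sigma$ has the orthogonal quaternionic structure
$$I_1(a,b)=(*a,-*b),\qquad I_2(a,b)=(*b,*a),\qquad I_3(a,b)=(-b,a).$$

### 1.3. The first and second variations

We treat both situations at once, with the following notation.

| | Section 1.1 | Section 1.2 |
|---|---|---|
| base $Y$ | $X$ | $\Sigma$ |
| rank four bundle $W$ | $T^*X$ | $T^*\Sigma\oplus T^*\Sigma$ |
| configuration $\mathbf A$ | $A$ | $(A,\phi)$ |
| operator $\nabla$ | $\nabla_A$ | $(\nabla_A,\phi)$ |

Here $\nabla$ maps $\Gamma(E)$ to $\Gamma(W\otimes E)$, for any vector bundle $E$ associated to $P$. The configurations form an affine space over $\Gamma(W\otimes V)$. The *components* $c_\nu$ of a section $c$ of $W\otimes V$ are taken in a local orthonormal frame of $W$.

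Set $\theta=0$ on $\Sigma$, and define
$$L:\Gamma(V)\to\Gamma(W\otimes V),\qquad Lf=\nabla f+\theta\otimes f .$$
In the two cases, the formal adjoint is
$$L^*a=d_A^*a+\langle\theta,a\rangle,\qquad L^*(a,b)=d_A^*a-\sum_\nu[\phi_\nu,b_\nu].\tag{1.2}$$

**Lemma 1.1.** *For every $c\in\Gamma(W\otimes V)$,*
$$\mu_i(\mathbf A+c)=\mu_i(\mathbf A)+L^*I_ic+\tfrac12\sum_\nu[(I_ic)_\nu,c_\nu].$$

*Proof.* On $X$ we have $F_{A+c}=F_A+d_Ac+\frac12[c\wedge c]$, and the quadratic term is given by (1.1). For the linear term,
$$d_A^*I_ic=*d_A(\omega_i\wedge c)=\langle d_Ac,\omega_i\rangle+\langle I_i\theta,c\rangle=\langle d_Ac,\omega_i\rangle-\langle\theta,I_ic\rangle .$$
Thus $L^*I_ic=\langle d_Ac,\omega_i\rangle$.

On $\Sigma$, write $c=(a,b)$. By (1.2), the three terms $L^*I_ic$ are
$$*d_Aa-*[\phi\wedge b],\qquad *d_Ab+*[a\wedge\phi],\qquad -d_A^*b+\sum_\nu[a_\nu,\phi_\nu].$$
The three quadratic terms in the statement are
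$$[a_1,a_2]-[b_1,b_2],\qquad [a_1,b_2]-[a_2,b_1],\qquad [a_1,b_1]+[a_2,b_2].$$
These agree with the expansions of $\mu_1,\mu_2,\mu_3$. ∎

The energy is $\mathcal E(\mathbf A)=\sum_i\|\mu_i\|^2$. By Lemma 1.1, $\mathbf A$ is a critical point if and only if
$$\sum_iI_iL\mu_i=0 .\tag{1.3}$$
The coefficient of $t^2$ in $\mathcal E(\mathbf A+tc)$ is
$$Q(c)=\sum_i\|L^*I_ic\|^2+\langle Tc,c\rangle,\qquad Tc=\sum_i[\mu_i,I_ic].\tag{1.4}$$
The endomorphism $T$ is symmetric, because $I_i$ and $\operatorname{ad}\mu_i$ are skew and commute.

**Definition 1.2.** The *Morse index* $\operatorname{ind}(\mathbf A)$ of a critical point is the maximal dimension of a subspace of $\Gamma(W\otimes V)$ on which $Q$ is negative definite. The critical point is *weakly stable* if its Morse index is zero.

## 2. The deformation operator and the Morse index

In this section we obtain test variations from the index theorem and average $Q$ over them. We write $I_0=1$ and $\mu=(\mu_1,\mu_2,\mu_3)$.

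### 2.1. The deformation operator

Define $D:\Gamma(W\otimes V)\to\Gamma(V)^{\oplus4}$ by
$$Dc=(L^*c,\ L^*I_1c,\ L^*I_2c,\ L^*I_3c).$$
Up to terms of order zero and a bundle isomorphism, $D$ is $d_A^*\oplus d_A^+$ on $X$, and two copies of $d_A^*\oplus d_A$ on $\Sigma$. Hence it is elliptic. Its Fredholm index is [1, 5]
$$d=\begin{cases}-2p_1(V)-4\dim G&\text{on a K3 surface,}\\ -2p_1(V)&\text{on a torus or on }S^1\times S^3,\\ 4(g-1)\dim G&\text{on }\Sigma .\end{cases}\tag{2.1}$$
For $G=\mathrm{SU}(n)$ one has $-2p_1(V)=4n\,c_2$.

Put $N=\ker D$.

**Lemma 2.1.** *The space $N$ is invariant under $I_1,I_2,I_3$, and $d$ is a multiple of $4$. If $\mathbf A$ is a critical point with $\mu\not\equiv0$, then $\dim N\ge d+4$.*

*Proof.* The invariance of $N$ is immediate from the definition of $D$. The adjoint of $D$ is
$$D^*(f_0,f_1,f_2,f_3)=Lf_0-\sum_{i=1}^3I_iLf_i .$$
Identify $(f_0,\dots,f_3)$ with $f_0-if_1-jf_2-kf_3\in\mathbb H\otimes\Gamma(V)$. Then $D^*(u\otimes f)=u\,Lf$, so $\ker D^*$ is also a quaternionic vector space. Thus $4$ divides $d$.

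At a critical point, (1.3) says that $(0,\mu_1,\mu_2,\mu_3)\in\ker D^*$. If $\mu\not\equiv0$, it follows that $\dim\ker D^*\ge4$. ∎

**Lemma 2.2.** *Suppose that $\theta=0$ and that $f_0,\dots,f_3\in\Gamma(V)$ commute with all the $\mu_i$. Then*
$$\|D^*(f_0,\dots,f_3)\|^2=\sum_{\alpha=0}^3\|\nabla f_\alpha\|^2 .$$

*Proof.* The infinitesimal gauge transformation $f$ changes $\mathbf A$ by $\nabla f=Lf$, and changes $\mu_i$ by $[\mu_i,f]$. Lemma 1.1 therefore gives $L^*I_iLf=[\mu_i,f]$. Each cross term in $\|D^*(f_0,\dots,f_3)\|^2$ has the form $\pm\langle L^*I_iLf_\alpha,f_\beta\rangle$ with $i\ne0$, and so vanishes. ∎

In particular, an irreducible anti-self-dual connection on a K3 surface has $\ker D^*=0$. Such a connection can exist only if $d\ge0$.

### 2.2. Averaging the Hessian

The unit quaternions act by isometries on $W$ through $I_1,I_2,I_3$, and this action preserves $N$.

**Lemma 2.3.** *Let $\mathbf A$ be a critical point, and let $S$ be a finite non-empty set of unit quaternions with $\sum_{u\in S}u^{-1}Tu=0$. Let $N_1\subset N$ be a subspace in which the only solution of*
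$$Tuc=0\quad\text{for all }u\in S$$
*is $c=0$. Then $\operatorname{ind}(\mathbf A)\ge\dim N_1/|S|$.*

*Proof.* The operator $H=D^*D+T$ is self-adjoint, elliptic and bounded below. By (1.4),
$$\langle Hc,c\rangle=Q(c)+\|L^*c\|^2 .\tag{2.2}$$
Let $K$ be the sum of the eigenspaces of $H$ with negative eigenvalue. By (2.2), $Q$ is negative definite on $K$, so $\dim K\le\operatorname{ind}(\mathbf A)$.

Suppose that $c\in N_1$ satisfies $uc\perp K$ for all $u\in S$. Since $H\ge0$ on $K^\perp$, each number $\langle Huc,uc\rangle$ is non-negative. On the other hand $Duc=0$, and so
$$\sum_{u\in S}\langle Huc,uc\rangle=\sum_{u\in S}\langle u^{-1}Tuc,c\rangle=0 .$$
Hence every term vanishes. The eigenfunction expansion of $uc\in K^\perp$ then gives $Huc=0$, that is, $Tuc=0$. By hypothesis, $c=0$.

We have shown that $|S|\dim K$ linear conditions cut $N_1$ down to zero. Therefore $\dim N_1\le|S|\dim K$. ∎

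Define the space of *commuting deformations* by
$$N_0=\{c\in N:\ [\mu_i,c_\nu]\equiv0\ \text{ for all }i,\nu\}.$$

**Proposition 2.4.** *For every $G$ and every critical point with $\mu\not\equiv0$,*
$$\operatorname{ind}(\mathbf A)\ \ge\ \tfrac14(\dim N-\dim N_0)\ \ge\ 1+\tfrac14(d-\dim N_0).$$

*Proof.* Take $S=\{I_0,I_1,I_2,I_3\}$. For $i=1,2,3$, two elements of $S$ commute with $I_i$ and two anticommute with it. Hence $\sum_{u\in S}u^{-1}Tu=0$. For $j=1,2,3$ we also have
$$TI_jc+I_jTc=\sum_i[\mu_i,(I_iI_j+I_jI_i)c]=-2[\mu_j,c].$$
So if $c\in N$ and $Tuc=0$ for all $u\in S$, then $c\in N_0$. Now apply Lemma 2.3 to a complement of $N_0$ in $N$, and use Lemma 2.1. ∎

## 3. Commuting fields and reducibility

It remains to control $N_0$. In this section $\mathbf A$ is a critical point.

### 3.1. Analyticity and local stabilizers

Near any point we may choose a Coulomb gauge [17]. In this gauge, (1.3) expresses the Hodge Laplacian of $A$, and of $\phi$ if present, as a real analytic function of the point, the fields and their first derivatives. By Morrey's theorem [12], smooth solutions of real analytic elliptic systems are real analytic. So $\mathbf A$ is real analytic in these gauges.

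The transition functions $h$ satisfy $dh=hA'-Ah$, and so they are real analytic as well. The $\mu_i$ are then real analytic, and so are all elements of $N$, by the ellipticity of $D$.

**Definition 3.1.** For $y\in Y$, let $\mathfrak c_y\subset V_y$ be the set of values at $y$ of germs of sections $v$ of $V$ with $\nabla v=0$. We call $\mathbf A$ *locally irreducible* if $\mathfrak c_y=0$ for all $y$.

For a real analytic connection, the local holonomy group at each point equals the restricted holonomy group [10, Ch. II, §10]. Hence a germ $v$ as above extends to an $A$-parallel section over the universal cover of $Y$. On $\Sigma$, the relation $[\phi,v]=0$ persists by analyticity.

It follows that $\mathfrak c$ is a flat real analytic subbundle of $V$, preserved by $\nabla$. A K3 surface is simply connected, so there local irreducibility is ordinary irreducibility: $V$ has no non-zero parallel section.

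### 3.2. Fields with commuting components

**Lemma 3.2.** *Let $U\subset Y$ be a non-empty open set.*

1. *If $c\in N$ and the components of $c$ commute with each other at every point of $U$, then $c\in\Gamma(W\otimes\mathfrak c)$.*
2. *If $\mu_1,\mu_2,\mu_3$ commute with each other at every point of $U$, then $\mu_i\in\Gamma(\mathfrak c)$ for all $i$.*

*Proof.* Choose a faithful unitary representation of $G$, with associated bundle $E$. Then $V$ is a parallel subbundle of $\mathfrak u(E)$, and the formulas for $L$ and $L^*$ make sense on $\mathfrak u(E)$.

(1) At each point of $U$, the components of $c$ can be diagonalized simultaneously. Shrink $U$ to a small ball about a point where the number of joint eigenspaces is maximal. There we have a smooth orthogonal decomposition $E=\bigoplus E_j$, with projections $\pi_j$, such that
$$c=\sqrt{-1}\,\sum_j\lambda_j\otimes\pi_j .$$
The $\lambda_j$ are sections of $W$ which are pairwise distinct at every point.

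Write $\nabla=\sum_j\pi_j\nabla\pi_j+\xi$ on $E$. The off-diagonal part $\xi$ is a tensor, with blocks
$$\xi_{jk}=\pi_j\nabla\pi_k\in\Gamma\big(W\otimes\operatorname{Hom}(E_k,E_j)\big),\qquad j\ne k .$$
Accordingly,
$$Lf=L_0f+[\xi,f],\qquad L^*c=L_0^*c-\sum_\nu[\xi_\nu,c_\nu],$$
where $L_0$ and $L_0^*$ send block diagonal sections to block diagonal sections.

For $j\neq k$, the $(j,k)$ block of the equation $L^*I_\alpha c=0$ is therefore
$$\big\langle\xi_{jk},\,I_\alpha(\lambda_k-\lambda_j)\big\rangle_W=0,\qquad\alpha=0,1,2,3 .$$
Since $\lambda_k\ne\lambda_j$ and $W$ has rank four, the vectors $I_\alpha(\lambda_k-\lambda_j)$ form a frame of $W$. Hence $\xi=0$, which means that $\nabla$ annihilates each $\pi_j$ as a section of $\operatorname{End}E$.

Fix $y\in U$. Each $c_\nu(y)$ is the value at $y$ of a constant linear combination $v$ of the $\pi_j$. This section satisfies $\nabla v=0$. It lies in $V$ throughout $U$, because it does so at $y$ and $V$ is parallel. Thus $c_\nu(y)\in\mathfrak c_y$. So $c$ takes values in $W\otimes\mathfrak c$ on $U$, and hence on all of $Y$ by analyticity.

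(2) In the same way, write $\mu_i=\sqrt{-1}\sum_jm_{ij}\pi_j$ on a ball, where the real triples $(m_{1j},m_{2j},m_{3j})$ are pairwise distinct. The $(j,k)$ block of (1.3) is
$$\Big(\sum_i(m_{ik}-m_{ij})I_i\Big)\xi_{jk}=0 .$$
A non-zero quaternion is invertible, so $\xi=0$. We conclude as before. ∎

**Definition 3.3.** We call $\mu$ *non-degenerate* if, at every point $y$ of some non-empty open set, the centralizer of $\{\mu_1(y),\mu_2(y),\mu_3(y)\}$ in $V_y$ is abelian.

For example, this holds if some linear combination of the $\mu_i$ is a regular element of $V_y$ at one point $y$.

**Proposition 3.4.** *Let $\mathbf A$ be locally irreducible, with $\mu\not\equiv0$.*

1. *If $\mu$ is non-degenerate, then $N_0=0$.*
2. *If $\mathfrak g=\mathfrak{su}(2)$ or $\mathfrak{su}(3)$, then $\mu$ is non-degenerate.*

*Proof.* (1) Let $c\in N_0$. Its components lie in the centralizer of the $\mu_i$, so they commute with each other on an open set. Since $\mathfrak c=0$, Lemma 3.2(1) gives $c=0$.

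(2) By Lemma 3.2(2), there is a point at which the $\mu_i$ do not all commute. The same is then true on a neighbourhood of that point.

A non-commuting set of skew-Hermitian matrices of size two or three acts either irreducibly, or as a sum of irreducible representations of dimensions two and one. In both cases its centralizer is abelian, by Schur's lemma. ∎

## 4. The main theorem

We now combine the previous two sections, and deal separately with reducible critical points in rank one.

**Theorem 4.1.** *Let $\mathbf A$ be a critical point of $\mathcal E$ with $\mu\not\equiv0$, and let $d$ be given by (2.1). Then*
$$\operatorname{ind}(\mathbf A)\ \ge\ 1+\frac d4$$
*in each of the following cases:*

- **(a)** *$\mathfrak g=\mathfrak{su}(2)$, provided $d\neq0$ if $Y$ is a four-torus;*
- **(b)** *$\mathfrak g=\mathfrak{su}(3)$ and $\mathbf A$ is locally irreducible;*
- **(c)** *$G$ is arbitrary, $\mathbf A$ is locally irreducible and $\mu$ is non-degenerate.*

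*Proof.* Since $4$ divides $d$, there is nothing to prove if $d<0$. Assume $d\ge0$.

If $\mathbf A$ is locally irreducible, then $N_0=0$ in all three cases by Proposition 3.4, and the result follows from Proposition 2.4. It remains to treat the case $\mathfrak g=\mathfrak{su}(2)$ with $\mathfrak c\ne0$.

*Step 1: the form of $\mu$.* The components of $F_A$ and of $\phi$ commute with $\mathfrak c$. If $\mathfrak c$ had rank at least two they would vanish, and so would $\mu$. Hence $\mathfrak c$ is a flat real line bundle, and $F_A$, $\phi$ and the $\mu_i$ take values in it.

This cannot happen on $S^1\times S^3$. Indeed, on a double cover trivializing $\mathfrak c$, the form $F_A^+$ would be a non-zero harmonic two-form, whereas that cover has $b_2=0$.

In the other cases $\theta=0$. By (1.3), and Lemma 2.2 applied to $(0,\mu_1,\mu_2,\mu_3)$, each $\mu_i$ is parallel. Thus $\mu_i=m_i\zeta$, where $\zeta$ is a parallel unit section of $\mathfrak c$ and the constants $m_i$ are not all zero. Consequently
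$$Tc=[\zeta,Ic],\qquad I=\sum_im_iI_i\neq0 .$$

*Step 2: averaging.* Choose a unit imaginary quaternion $J$ which anticommutes with $I$. Then $T+J^{-1}TJ=0$.

The splitting $V=\mathfrak c\oplus\mathfrak c^\perp$ is preserved by $\nabla$, so it induces a splitting $D=D_{\mathfrak c}\oplus D'$. The endomorphism $T$ is injective on $W\otimes\mathfrak c^\perp$. Lemma 2.3, with $S=\{1,J\}$ and $N_1=\ker D'$, gives
$$\operatorname{ind}(\mathbf A)\ \ge\ \tfrac12\dim\ker D'\ \ge\ \tfrac12\big(d-\operatorname{index}D_{\mathfrak c}\big).$$

*Step 3: the count.* By the index theorem, $D_{\mathfrak c}$ has the same index as the operator with trivial real coefficients. This index is $-4$ on a K3 surface, $0$ on a torus, and $4(g-1)$ on $\Sigma$. We obtain the following bounds.

- On a K3 surface, $\operatorname{ind}(\mathbf A)\ge2+d/2$.
- On a torus, $\operatorname{ind}(\mathbf A)\ge d/2$, where $d\ge4$.
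- On $\Sigma$, $\operatorname{ind}(\mathbf A)\ge4(g-1)$, where $d=12(g-1)$ and $g\ge2$.

Each of these bounds is at least $1+d/4$. ∎

*Proof of Theorems A, B and C.* Theorem A is case (a) on a K3 surface. For Theorem B, choose the orientation so that $c_2>0$; the structure of Section 1.1 exists for both orientations of these manifolds. Then $d=8c_2>0$ and case (a) applies. Theorem C is case (a) with $d=12(g-1)$. ∎

For unitary groups of higher rank, cases (b) and (c) read as follows.

**Corollary 4.2.** *Let $G=\mathrm{SU}(n)$, and let $\mathbf A$ be a locally irreducible critical point with $\mu\not\equiv0$. If $n\ge4$, assume that $\mu$ is non-degenerate. Then*
$$\operatorname{ind}(\mathbf A)\ \ge\ \begin{cases}n\,c_2-n^2+2&\text{on a K3 surface,}\\ n\,c_2+1&\text{on a flat torus or on }S^1\times S^3,\\ (n^2-1)(g-1)+1&\text{on }\Sigma .\end{cases}$$
*In particular, on a K3 surface every irreducible weakly stable SU(3) Yang–Mills connection with $c_2\ge3$ is anti-self-dual.*

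## 5. An example in virtual dimension $-4$

We finish by showing that the hypothesis $d\ge0$ of Theorem A cannot be weakened to $d\geq -4$.

**Proposition 5.1.** *There is a K3 surface with a Ricci-flat Kähler metric, and an SO(3)-bundle over it with $d=-4$, which carries a weakly stable Yang–Mills connection that is neither self-dual nor anti-self-dual.*

*Proof.* Let $X\subset\mathbb P^3$ be the Fermat quartic, with hyperplane class $h$. If $\varepsilon^4=-1$, then $X$ contains the disjoint lines
$$\ell_\pm=\{x_0=\pm\varepsilon x_1,\ x_2=\pm\varepsilon x_3\}.$$
The class $e=[\ell_+]-[\ell_-]$ has type $(1,1)$ and satisfies $e^2=-4$ and $e\cdot h=0$. Let $M$ be a Hermitian line bundle with $c_1(M)=e$, and put $V=\mathbb R\oplus M$. Then $p_1(V)=-4$, so $d=-4$.

For small $t$, the Kähler class $h+te$ contains a unique Ricci-flat metric $g_t$ [18]. It depends smoothly on $t$, by the implicit function theorem. Choose unitary connections on $M$ with $g_t$-harmonic curvature, also depending smoothly on $t$. The induced connections $A_t$ on $V$ are Yang–Mills.

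The connection $A_0$ is anti-self-dual, because $e$ has type $(1,1)$ and $e\cdot h=0$. Its parallel sections form a space of dimension one, since $M$ is non-trivial. By Lemma 2.2, $\dim\ker D^*=4$, and so $\dim\ker D=d+4=0$. Thus $H=D^*D$ is strictly positive at $t=0$.

The lowest eigenvalue of $H$ is continuous in $t$, so $H$ remains strictly positive for small $t$. By (2.2), $Q$ is then positive definite on $\ker d_{A_t}^*$. At a critical point, $Q$ is unchanged by adding forms $d_{A_t}f$. Hence $A_t$ is weakly stable, and is strictly stable transversally to its gauge orbit.

For $t\ne0$ we have $e\cdot(h+te)=-4t\ne0$, so $A_t$ is not anti-self-dual. It is not self-dual either, because $e^2<0$. ∎

**Remark 5.2.** Two cases are not settled here. We do not classify the weakly stable connections on bundles with $d<0$. For groups other than those of types $\mathfrak{su}(2)$ and $\mathfrak{su}(3)$, Proposition 2.4 holds without restriction, but we have proved that $N_0$ vanishes only under the hypotheses of Theorem 4.1(c).
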